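# The computational threshold of the ferromagnetic Potts model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\beta_p(q,d)$ be the order–disorder threshold of the $q$-state Potts ferromagnet on the random $d$-regular graph. For $\beta>\beta_p$, approximating the partition function on graphs of maximum degree $d$ is #BIS-hard. Coja-Oghlan, Galanis, Goldberg, Ravelomanana, Štefankovič and Vigoda conjectured that there is a polynomial-time algorithm for all $\beta<\beta_p$. We prove this conjecture for all $q,d\ge3$. The algorithm is random-cluster Glauber dynamics started from the empty configuration. The result extends to real $q>2$ and to weighted graphs of unbounded degree.

The proof has two independent parts. First, we dominate the random-cluster model by the sign clusters of an integer-valued height function with a positive Fourier transform. This bounds the susceptibility on every graph up to $\beta_p$. Second, we show that on any graph a susceptibility bound implies efficient sampling at slightly higher temperature.

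## 1. Introduction

Let $G=(V,E)$ be a finite simple graph with $n\ge2$ vertices, $m\ge1$ edges and edge weights $w_e>0$. For $A\subseteq E$, write $w^A=\prod_{e\in A}w_e$, and let $\kappa(A)$ be the number of components of $(V,A)$. The *random-cluster measure* is
$$
\phi_{G,w}(A)=\frac{q^{\kappa(A)}w^A}{Z_G},\qquad Z_G=\sum_{A\subseteq E}q^{\kappa(A)}w^A .
$$
Edges of $A$ are *open*, and $u\leftrightarrow v$ means that an open path joins $u$ and $v$.

The model at inverse temperature $\beta$ has $w_e=e^\beta-1$. For integer $q$, $Z_G$ is then the partition function of the ferromagnetic Potts model, and colouring the components of a sample independently and uniformly gives a Potts sample [16].

One step of *Glauber dynamics* picks a uniformly random edge and resamples it conditionally on all other edges.

For $q>2$ and $d\ge3$, put
$$
\beta_p(q,d)=\log\frac{q-2}{(q-1)^{1-2/d}-1}.
$$
On the random $d$-regular graph, the model has a first-order transition at $\beta_p$ [15, 1]. This threshold is strictly larger than the uniqueness threshold $\beta_u$ of the $d$-regular tree.

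### Previous results

Galanis, Štefankovič, Vigoda and Yang [15, Theorem 1] proved that, for integers $q,d\ge3$ and $\beta>\beta_p$, approximating $Z_G$ on graphs of maximum degree $d$ is #BIS-hard. That is, it is at least as hard as approximately counting independent sets in bipartite graphs. Coja-Oghlan et al. [9, §1.6] conjectured that there is a polynomial-time approximation algorithm whenever $\beta<\beta_p$. They also proved that the standard Markov chains have exponential worst-case mixing time on random regular graphs for $\beta_u<\beta<\beta_p$.

On general graphs, the closest result is due to Carlson, Davies, Fraiman, Kolla, Potukuchi and Yap [7], improving on [6, 10]. They give a deterministic algorithm for $\beta\le(1-\varepsilon)\beta_p$ when $q$ and $d$ are sufficiently large in terms of $\varepsilon$. Coupling arguments give rapid mixing at higher temperatures [5]. For general $q$ and $d$, tractability was open even throughout $\beta<\beta_u$; see [4].

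On random regular graphs, sampling is now understood at all temperatures, through [3, 17, 13] and the recent work of Galanis and Štefankovič [14]. That paper records the problem on general graphs as open.

### New results

In algorithmic statements, $q$ and the edge weights are assumed rational. Throughout, $0<\varepsilon<1$.

**Theorem 1.** *Fix a real $q>2$, an integer $d\ge3$ and $0<\beta<\beta_p(q,d)$. There is a constant $C$ with the following property. On every $n$-vertex graph of maximum degree at most $d$, Glauber dynamics started from $\varnothing$ is within total variation distance $\varepsilon$ of the random-cluster measure at all times $t\ge(n/\varepsilon)^C$.*

*Consequently, $Z_G$ has a fully polynomial randomized approximation scheme (FPRAS) on these graphs. For integer $q$, the Potts model has a polynomial-time approximate sampler.*

Together with [15], this identifies $\beta_p$ as the computational threshold for all integers $q,d\ge3$, assuming #BIS has no FPRAS. The initial state matters: by [9, Theorem 1.2] and the comparison in [21], the worst-case mixing time of the same chain can be exponential when $\beta_u<\beta<\beta_p$.

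We prove a more general statement, with no degree bound. Put
$$
a=q-1,\qquad s_e=\frac{a(1+w_e)}{a+w_e}\in(1,a),
$$
and for $0<\delta<1$ consider the condition
$$
\prod_{e\ni v}s_e\le a^{2(1-\delta)}\qquad\text{for every }v\in V. \tag{$C_\delta$}
$$
If $w_e=e^\beta-1$, then
$$
s_e^{\,d}<a^2\iff a^{1-2/d}e^\beta<e^\beta+a-1\iff\beta<\beta_p(q,d). \tag{1}
$$

**Theorem 2.** *Fix $q>2$ and $0<\delta<1$. There is $C=C(q,\delta)$ with the following property. If $(G,w)$ satisfies $(C_\delta)$ and all weights lie in $[1/K,K]$, then Glauber dynamics from $\varnothing$ is within $\varepsilon$ of $\phi_{G,w}$ at all times $t\ge(nK/\varepsilon)^C$. Moreover, $Z_G$ has a randomized approximation scheme with running time polynomial in the input size, $K$ and $1/\varepsilon$.*

Writing $w_e=e^{\beta_e}-1$, we have $\log s_e\le\frac{q-2}{q-1}\beta_e$. So $(C_\delta)$ holds whenever
$$
\max_v\sum_{e\ni v}\beta_e\le(1-\delta)\,\frac{2(q-1)\log(q-1)}{q-2}.
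$$
The fraction on the right is exactly the critical coupling of the mean-field Potts model.

Theorem 2 follows from the next two results.

**Theorem 3 (susceptibility bound).** *If $q>2$ and $(C_\delta)$ holds, then for all $t\in\mathbb R^V$,*
$$
\sum_{u,v\in V}t_ut_v\,\phi_{G,w}(u\leftrightarrow v)\le M_\delta\sum_{v\in V}t_v^2,
\qquad M_\delta=1+\frac{q}{2\sinh^2(\delta\log a)} .
$$

**Theorem 4 (susceptibility implies sampling).** *Fix $q\ge1$, $M\ge1$ and $\gamma>1$. There is $C=C(q,M,\gamma)$ with the following property. Suppose that all weights $w_e$ lie in $[1/K,K]$ and that*
$$
\sum_{u,v\in U}\phi_{G,\gamma w}(u\leftrightarrow v)\le M|U|\qquad\text{for every }U\subseteq V. \tag{2}
$$
*Then Glauber dynamics for $\phi_{G,w}$ started from $\varnothing$ is within $\varepsilon$ of $\phi_{G,w}$ at all times $t\ge(nK/\varepsilon)^C$.*

Theorem 3 also shows that no sequence of graphs of maximum degree $d$ orders at a higher temperature than the random regular graph (Corollary 12). Theorem 4 needs no assumption on boundary conditions or on the geometry of $G$.

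We do not treat $\beta=\beta_p$ or give a deterministic algorithm. The exponent in Theorem 2 is $O_q(\delta^{-3})$.

### Ideas and their sources

Bencs, Borbényi and Csikvári [1] approximate the model on regular graphs of large girth by an Ising model whose field vanishes at $\beta_p$. Its spin flip exchanges an ordered phase with the disordered phase. Combining this reflection with the exchange of two colours suggests a model with one phase for each integer. Section 3 constructs such a model on every graph and proves that its clusters dominate the random-cluster measure. Its correlations are then bounded by Fourier positivity, a classical tool for integer-valued fields (see [12]).

Theorem 3 does not show that clusters have logarithmic size. Section 4 shows instead that they can be explored with a frontier of logarithmic size. For this we apply Hutchcroft's ghost-field argument [19] to the weakly reachable sets used in the theory of treedepth [20].

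The exploration gives a weak Poincaré inequality, by an argument related to the cutwidth bound of [2] and the transport flows of [8]. The use of weak Poincaré inequalities with annealing follows [18]. The final monotone comparison with the unmodified chain is as in [14].

## 2. Preliminaries

We use the following standard facts for $q\ge1$ [16, Chapters 2 and 3].

* Given the other edges, $e$ is open with probability $w_e/(1+w_e)$ if its endpoints are connected without $e$. Otherwise it is open with probability $w_e/(q+w_e)$.
* The measure is *monotonic*: the probability that an edge is open, given the states of any set of other edges, is increasing in those states.
* Increasing functions are positively correlated (the FKG inequality).
* The probability of an increasing event does not increase when weights are lowered or edges are deleted.

Write $\omega_e$ for the indicator that $e$ is open. Direct differentiation gives
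$$
\frac{d}{d\log\lambda}\,\phi_{G,\lambda w}(f)=\sum_e\operatorname{Cov}_{\phi_{G,\lambda w}}(f,\omega_e). \tag{3}
$$
The *cycle rank* $c(A)=|A|-n+\kappa(A)$ is increasing in $A$ and additive over components.

We also need the two-function form of the OSSS inequality for monotonic measures. A decision tree queries edges one at a time, choosing each query from the previous answers.

**OSSS inequality** (Duminil-Copin, Raoufi and Tassion [11]; in this form, [19, §2.3]). *Let $\mu$ be a monotonic measure on $\{0,1\}^E$. Let $f,g$ be $\{0,1\}$-valued functions, with $f$ increasing. If a decision tree determines $g$ and queries each edge $e$ with probability $r_e$, then*
$$
\operatorname{Cov}_\mu(f,g)\le\sum_e r_e\operatorname{Cov}_\mu(f,\omega_e). \tag{4}
$$

## 3. Proof of the susceptibility bound

Throughout this section, $q>2$ and $(C_\delta)$ holds. The numbers $s_e$ satisfy the identity
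$$
\frac{s_e-1}{w_e}+\frac{s_e}{a}=\frac{a-1}{a+w_e}+\frac{1+w_e}{a+w_e}=1. \tag{5}
$$
Put
$$
\rho_v=a^{-1}\prod_{e\ni v}s_e^{1/2}.
$$
Condition $(C_\delta)$ says that $\rho_v\le a^{-\delta}<1$.

### 3.1 The height function

Call a pair $h\in\mathbb Z^V$, $F\subseteq E$ *compatible* if $h_u=h_v$ for all $uv\in F$. Give each compatible pair the weight
$$
W(h,F)=(q-2)^{\kappa(F)}\,w^F\prod_{e=uv\in E}s_e^{-|h_u-h_v|/2}\prod_{v\in V}\rho_v^{|h_v|}. \tag{6}
$$
The total weight is finite because every $\rho_v<1$. Let $\mathbf E$ denote expectation under the normalized weights. Put $\sigma_v=\operatorname{sgn}(h_v)\in\{-1,0,1\}$.

**Lemma 5.** *For every $t\in\mathbb R^V$,*
$$
\sum_{u\ne v}t_ut_v\,\mathbf E[\sigma_u\sigma_v]\le\frac{1}{\sinh^2(\delta\log a)}\sum_vt_v^2 .
$$

*Proof.* For $0<r<1$, summing geometric series gives
$$
P_r(\theta):=\sum_{k\in\mathbb Z}r^{|k|}e^{ik\theta}=\frac{1-r^2}{|1-re^{i\theta}|^2}>0
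$$
and
$$
\sum_{k\in\mathbb Z}\operatorname{sgn}(k)\,r^{|k|}e^{ik\theta}=P_r(\theta)\,\frac{2ir\sin\theta}{1-r^2}. \tag{7}
$$
In particular, $k\mapsto r^{|k|}$ is the Fourier transform of a positive measure on the circle. So is $k\mapsto\mathbf 1\{k=0\}$.

The total weight of a given $h$ is $Q(h)\prod_v\rho_v^{|h_v|}$, where
$$
Q(h)=\sum_{F\subseteq E}(q-2)^{\kappa(F)}w^F\prod_{uv\in F}\mathbf 1\{h_u-h_v=0\}\prod_{e=uv\in E}s_e^{-|h_u-h_v|/2}.
$$
Fourier transforms of finite positive measures are closed under products and nonnegative linear combinations. Hence
$$
Q(h)=\int e^{i\langle\theta,h\rangle}\,\Lambda(d\theta)
$$
for some finite positive measure $\Lambda$ on $(\mathbb R/2\pi\mathbb Z)^V$.

Let $\Lambda'$ be the probability measure proportional to $\prod_vP_{\rho_v}(\theta_v)\,\Lambda(d\theta)$, and put
$$
\psi_v(\theta)=\frac{2\rho_v\sin\theta_v}{1-\rho_v^2},\qquad\text{so that}\qquad|\psi_v|\le\frac1{\sinh(\delta\log a)} .
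$$
The sum over $h$ converges absolutely, so it may be taken inside the integral. By (7), for $u\ne v$,
$$
\mathbf E[\sigma_u\sigma_v]=-\int\psi_u\psi_v\,d\Lambda'.
$$
Therefore
$$
\sum_{u\ne v}t_ut_v\,\mathbf E[\sigma_u\sigma_v]
=\int\Big[\sum_vt_v^2\psi_v^2-\Big(\sum_vt_v\psi_v\Big)^2\Big]d\Lambda'
\le\frac{\sum_vt_v^2}{\sinh^2(\delta\log a)} .\qquad\square
$$

### 3.2 Its sign clusters

For $e=uv$, put
$$
\ell_e=\tfrac12\big(|h_u|+|h_v|-|h_u-h_v|\big).
$$
Thus $\ell_e=\min(|h_u|,|h_v|)$ if $h_uh_v>0$, and $\ell_e=0$ otherwise. By the definition of $\rho_v$,
$$
W(h,F)=(q-2)^{\kappa(F)}\,w^F\prod_va^{-|h_v|}\prod_es_e^{\ell_e}.
$$
For each $e\notin F$, expand $s_e^{\ell_e}=1+(s_e^{\ell_e}-1)$. This writes $W(h,F)$ as the sum, over all $A$ with $F\subseteq A\subseteq E$, of the nonnegative weights
$$
(q-2)^{\kappa(F)}\prod_va^{-|h_v|}\prod_{e\in F}w_es_e^{\ell_e}\prod_{e\in A\setminus F}(s_e^{\ell_e}-1). \tag{8}
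$$
These weights define a joint law of $(h,F,A)$. Let $\pi$ be the marginal law of $A$.

If (8) is nonzero, then $\sigma$ is constant on each component of $(V,A)$. Moreover, all edges of a component with sign zero belong to $F$.

For a connected subgraph $H$ of $G$, possibly a single vertex, define $y(H)$ by
$$
w^{E(H)}y(H)=\sum_{h,F}(q-2)^{\kappa_H(F)}\prod_{v\in V(H)}a^{-h_v}\prod_{e\in F}w_es_e^{\ell_e}\prod_{e\in E(H)\setminus F}(s_e^{\ell_e}-1). \tag{9}
$$
The sum is over compatible pairs $h:V(H)\to\{1,2,\dots\}$ and $F\subseteq E(H)$, and $\kappa_H(F)$ counts the components of $(V(H),F)$. The sum is finite, since each term is at most a constant times $\prod_{v\in V(H)}\rho_v^{h_v}$.

For fixed $A$, the weight (8) factorizes over the components $C$ of $(V,A)$. Sign zero on $C$ contributes $(q-2)w^{E(C)}$. Each of the two nonzero signs contributes $w^{E(C)}y(C)$. Hence
$$
\pi(A)\propto w^A\prod_C\big(q-2+2y(C)\big). \tag{10}
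$$
Given $A$, the signs of the components are independent and symmetric. The sign of $C$ is nonzero with probability
$$
\frac{2y(C)}{q-2+2y(C)}. \tag{11}
$$

### 3.3 Stochastic domination

For a positive function $z$ on the connected subgraphs of $G$, put
$$
\Pi_z(A)=\prod_{C\text{ component of }(V,A)}z(C).
$$
Call $z$ *admissible* if it equals $1$ on single vertices and $\Pi_z$ is increasing in $A$. An admissible function satisfies $z\ge1$.

**Lemma 6.** *If $z$ is admissible and $0\le b\le1$, then $1-b+bz$ is admissible.*

*Proof.* The function $\Pi_z$ is increasing if and only if both of the following hold:

* $z(H+e)\ge z(H)$ whenever both ends of $e$ lie in $H$.
* $z((H\cup H')+e)\ge z(H)z(H')$ whenever $e$ joins vertex-disjoint connected subgraphs $H$ and $H'$.

The first inequality is clearly preserved. The second is preserved because, for $x,x'\ge1$,
$$
(1-b+bxx')-(1-b+bx)(1-b+bx')=b(1-b)(x-1)(x'-1)\ge0.\qquad\square
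$$

**Lemma 7.** *The function $y$ is admissible.*

*Proof.* We show that $y$ is a fixed point of an operator that preserves admissibility, and that iterating this operator converges to $y$.

*Step 1: a recursion.* In (9), substitute $h=1+h'$ with $h'\ge0$. Then $\ell_e=1+\ell'_e$, where $\ell'_e$ is computed from $h'$. The edge factors become
$$
w_es_e^{\ell_e}=s_e\cdot w_es_e^{\ell'_e},\qquad
s_e^{\ell_e}-1=(s_e-1)+s_e\,(s_e^{\ell'_e}-1).
$$
Expand the product over $E(H)\setminus F$. Let $A'$ consist of $F$ and the edges at which the second summand is chosen.

For fixed $A'$, take out the factor
$$
a^{-|V(H)|}\prod_{e\in E(H)\setminus A'}(s_e-1)\prod_{e\in A'}s_e.
$$
What remains is the weight (8) for $(h',F,A')$ on $H$, restricted to $h'\ge0$. On each component $C$ of $(V(H),A')$, either $h'\equiv0$ or $h'\ge1$ throughout. So $C$ contributes $w^{E(C)}(q-2+y(C))$. Dividing by $w^{E(H)}$ gives
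$$
y(H)=a^{-|V(H)|}\sum_{A'\subseteq E(H)}\ \prod_{e\in E(H)\setminus A'}\frac{s_e-1}{w_e}\ \prod_{e\in A'}s_e\ \prod_C\big(a-1+y(C)\big).
$$

Let $\xi\subseteq E$ contain each edge $e$ independently with probability $s_e/a$. By (5), $e$ is absent with probability $(s_e-1)/w_e$. The graph $(V(H),A')$ has $|V(H)|-|A'|+c(A')$ components. The last display therefore says that $y=\Psi y$, where
$$
(\Psi z)(H)=\mathbb E_\xi\Bigg[a^{c(\xi\cap E(H))}\prod_{C\text{ component of }(V(H),\,\xi\cap E(H))}\frac{a-1+z(C)}{a}\Bigg]. \tag{12}
$$

*Step 2: $\Psi$ preserves admissibility.* Let $z$ be admissible. By Lemma 6, so is $z'=(a-1+z)/a$. Clearly $\Psi z=1$ on single vertices. By the independence of the edges of $\xi$ and the additivity of cycle rank,
$$
\Pi_{\Psi z}(A)=\mathbb E_\xi\big[a^{c(A\cap\xi)}\,\Pi_{z'}(A\cap\xi)\big].
$$
Since $a>1$, the expression inside the expectation is increasing in $A$ for every $\xi$. So $\Psi z$ is admissible.

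*Step 3: convergence.* Let $z_0\equiv1$ and $z_{j+1}=\Psi z_j$. Every $z_j$ is admissible. In (12), the value $z(H)$ itself appears only when $\xi\supseteq E(H)$. Hence
$$
(\Psi z)(H)=\alpha_H\,z(H)+L_H(z),
$$
where $L_H$ is a polynomial in the values of $z$ on connected graphs with fewer edges than $H$. It is a constant when $H$ is a single vertex. The coefficient satisfies
$$
0<\alpha_H=a^{-|V(H)|}\prod_{e\in E(H)}s_e\le\prod_{v\in V(H)}\rho_v<1.
$$

We prove $z_j(H)\to y(H)$ by induction on $|E(H)|$. The induction hypothesis and $y=\Psi y$ give
$$
z_{j+1}(H)-y(H)=\alpha_H\big(z_j(H)-y(H)\big)+o(1).
$$
Since $\alpha_H<1$, the difference tends to zero. Admissibility is preserved under pointwise limits, so $y$ is admissible. $\square$

*Proof of Theorem 3.* By (10),
$$
\pi(A)\propto\phi_{G,w}(A)\,\Pi_z(A),\qquad z=1-\frac2q+\frac2q\,y.
$$
By Lemmas 6 and 7, $\Pi_z$ is increasing. The FKG inequality for $\phi_{G,w}$ then gives $\phi_{G,w}(u\leftrightarrow v)\le\pi(u\leftrightarrow v)$.

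Since $y\ge1$, the probability (11) is at least $2/q$. Signs of distinct components are conditionally independent and have mean zero. Thus
$$
\mathbf E[\sigma_u\sigma_v]\ge\frac2q\,\pi(u\leftrightarrow v)\ge\frac2q\,\phi_{G,w}(u\leftrightarrow v).
$$
Apply Lemma 5 to the vector $(|t_v|)_{v\in V}$ to get
$$
\sum_{u\ne v}t_ut_v\,\phi_{G,w}(u\leftrightarrow v)\le\frac{q}{2\sinh^2(\delta\log a)}\sum_vt_v^2.
$$
Adding the diagonal terms proves the theorem. $\square$

## 4. From susceptibility to sampling

Throughout this section, assume the hypotheses of Theorem 4. Write $\phi_\lambda=\phi_{G,\lambda w}$ and $\phi=\phi_1$.

### 4.1 An ordering of the vertices

By (2), every nonempty $U\subseteq V$ contains a vertex $x$ with $\sum_{u\in U}\phi_\gamma(x\leftrightarrow u)\le M$. Starting from $U=V$, remove such vertices one at a time. Order $V$ by time of removal, with earlier vertices smaller. Then
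$$
\sum_{u\ge x}\phi_\lambda(x\leftrightarrow u)\le M\qquad(x\in V,\ 1\le\lambda\le\gamma). \tag{13}
$$
This ordering is used only in the analysis.

For a configuration and a vertex $x$, define
$$
R_x=\{u\in V:\text{ some open path from }x\text{ to }u\text{ has all its vertices}\le u\}.
$$
The set $R_x$ contains $x$ and is increasing in the configuration. By (13), $\phi_\lambda(|R_x|)\le M$ for all $x$ and all $1\le\lambda\le\gamma$.

**Lemma 8.** *For every $x\in V$ and every integer $k\ge8M$,*
$$
\phi(|R_x|\ge k)\le\gamma^{-k/(4M)}.
$$

*Proof.* Let $f=\mathbf 1\{|R_x|\ge k\}$ and $p(\lambda)=\phi_\lambda(f)$. We may assume $f\not\equiv0$. Fix $\lambda\in[1,\gamma]$, and take all covariances under $\phi_\lambda$.

Let $\Gamma\subseteq V$ contain each vertex independently with probability $1/k$, independently of the edges. For fixed $\Gamma$, put $g_\Gamma=\mathbf 1\{R_x\cap\Gamma\ne\varnothing\}$. Its average over $\Gamma$ is $1-(1-1/k)^{|R_x|}$. This average is always at most $|R_x|/k$, and it is at least $1-e^{-1}$ when $f=1$. Therefore
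$$
\mathbb E_\Gamma\operatorname{Cov}(f,g_\Gamma)\ge p(\lambda)\Big(1-e^{-1}-\frac Mk\Big)\ge\frac{p(\lambda)}2 .
$$

For fixed $\Gamma$, determine $g_\Gamma$ as follows. For each $u\in\Gamma$, explore the open component of $u$ in the subgraph induced by $\{v:v\le u\}$, querying only edges incident to that component. A vertex $v$ lies in this component exactly when $u\in R_v$. So the procedure determines $g_\Gamma$, and it queries an edge $vv'$ only if $\Gamma$ meets $R_v\cup R_{v'}$. Averaged over $\Gamma$, each edge is therefore queried with probability at most $2M/k$.

The covariances $\operatorname{Cov}(f,\omega_e)$ are nonnegative and do not depend on $\Gamma$. Averaging (4) over $\Gamma$ gives
$$
\frac{p(\lambda)}2\le\frac{2M}k\sum_e\operatorname{Cov}(f,\omega_e).
$$
By (3), $\frac{d\log p}{d\log\lambda}\ge k/(4M)$. Integrate from $\lambda=1$ to $\lambda=\gamma$ and use $p(\gamma)\le1$. $\square$

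### 4.2 An exploration with a small frontier

We query all edges of a configuration $X$ in an adaptive order $e_1,\dots,e_m$. Put $E_j=\{e_1,\dots,e_j\}$. The *frontier* $B_j$ is the set of vertices incident both to an open edge of $E_j$ and to an edge outside $E_j$.

The next query is chosen as follows, with ties broken in a fixed way.

* If $B_j\ne\varnothing$, query a new edge incident to the smallest vertex of $B_j$.
* If $B_j=\varnothing$, query any new edge.

**Lemma 9.** *If $B_j\ne\varnothing$ and $x=\min B_j$, then $B_j\subseteq R_x$.*

*Proof.* We show by induction on $j$ that any two vertices $u,v\in B_j$ are joined by an open path whose vertices are all at most $\max(u,v)$. Taking $u=x$ then gives the lemma.

The claim is vacuous for $B_0=\varnothing$. If $B_j=\varnothing$, then $B_{j+1}$ is empty or consists of endpoints of one open edge, so the claim holds.

Otherwise, let $x=\min B_j$ and $e_{j+1}=xx'$. If this edge is closed, then $B_{j+1}\subseteq B_j$. If it is open, then $B_{j+1}\subseteq B_j\cup\{x'\}$. For each $v\in B_j$ we have $v\ge x$, so there is an open path from $x$ to $v$ with all vertices at most $v$. Adding the edge $xx'$ connects $x'$ to $v$ through vertices at most $\max(x',v)$. $\square$

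By Lemmas 8 and 9 and a union bound, for every integer $k\ge8M$,
$$
\phi\big(\max_j|B_j|>k\big)\le n\gamma^{-k/(4M)}=:\eta_k. \tag{14}
$$

A small frontier limits the influence of the queried edges on the rest. For $\zeta\subseteq S\subseteq E$, let $\phi^{S,\zeta}$ be the conditional law on $E\setminus S$ given that the open edges of $S$ are exactly $\zeta$.

**Lemma 10.** *Let $\zeta'\subseteq\zeta\subseteq S$. Suppose that at most $k$ vertices are incident both to $\zeta$ and to $E\setminus S$. Then $\phi^{S,\zeta'}\le q^{2k}\phi^{S,\zeta}$ pointwise.*

*Proof.* For $A\subseteq E\setminus S$,
$$
\phi^{S,\zeta}(A)\propto w^Aq^{-|A|}q^{c(A\cup\zeta)}.
$$
The graph formed by $A\cup\zeta$ is obtained from disjoint copies of the graphs formed by $A$ and $\zeta$ by identifying at most $k$ pairs of vertices. Each identification raises the cycle rank by $0$ or $1$. Hence
$$
0\le c(A\cup\zeta)-c(A)-c(\zeta)\le k.
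$$
It follows that $q^{-k}\le\phi^{S,\zeta}(A)/\phi^{S,\varnothing}(A)\le q^k$. The same bounds hold for $\zeta'$, and the lemma follows. $\square$

### 4.3 A weak Poincaré inequality

For a real function $f$ on configurations, write
$$
\nabla_ef(A)=f(A\cup\{e\})-f(A\setminus\{e\}),\qquad
D(f)=\sum_e\phi\big((\nabla_ef)^2\big),
$$
and $\operatorname{osc}f=\max f-\min f$.

**Lemma 11.** *For every $f$ and every integer $k\ge8M$,*
$$
\operatorname{Var}_\phi f\le m^2q^{2k}D(f)+m\,\eta_k\,(\operatorname{osc}f)^2 .
$$

*Proof.* Generate $X\sim\phi$ along the exploration, using independent uniform variables $U_1,\dots,U_m$ on $[0,1]$. The edge $e_j$ is open when $U_j$ is at most its conditional probability of being open given $X\cap E_{j-1}$.

Let $\mathcal G_j$ be the $\sigma$-field generated by $U_1,\dots,U_j$, and put $f_j=\mathbb E[f(X)\mid\mathcal G_j]$. Then
$$
\operatorname{Var}_\phi f=\sum_{t=1}^m\mathbb E(f_t-f_{t-1})^2. \tag{15}
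$$
We fix $t$ and bound the corresponding term.

*A coupling.* Define a second configuration $Y$. It agrees with $X$ on $E_{t-1}$ and has $e_t$ closed. For $j>t$, the edge $e_j$ is open in $Y$ when $U_j$ is at most its conditional probability of being open given the states of $Y$ on $E_{j-1}$. The order of the edges is still that of the exploration of $X$.

By monotonicity, $Y\subseteq X$. For every $j\ge t$,
$$
\mathcal L(X\setminus E_j\mid\mathcal G_j)=\phi^{E_j,\,X\cap E_j},\qquad
\mathcal L(Y\setminus E_j\mid\mathcal G_j)=\phi^{E_j,\,Y\cap E_j}. \tag{16}
$$
Both identities follow by backward induction on $j$. Indeed, $e_{j+1}$ is $\mathcal G_j$-measurable, and in each configuration its state is drawn from the correct conditional law.

Given $\mathcal G_{t-1}$, let $p$ be the probability that $e_t\in X$. Let $\Delta$ be the conditional mean of $f(X)$ when $e_t$ is open, minus its conditional mean when $e_t$ is closed. By (16),
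$$
\mathbb E[f(X)-f(Y)\mid\mathcal G_t]=\mathbf 1\{e_t\in X\}\,\Delta.
$$
Jensen's inequality now gives
$$
\mathbb E(f_t-f_{t-1})^2=\mathbb E[p(1-p)\Delta^2]\le\mathbb E[p\Delta^2]\le\mathbb E\big(f(X)-f(Y)\big)^2. \tag{17}
$$

*A path from $Y$ to $X$.* For $t-1\le j\le m$, put
$$
X^{(j)}=(X\cap E_j)\cup(Y\setminus E_j).
$$
Then $X^{(t-1)}=Y$ and $X^{(m)}=X$. The configurations $X^{(j-1)}$ and $X^{(j)}$ differ at most at $e_j$.

Apply Cauchy–Schwarz on the event $\max_j|B_j|\le k$, and use (14) on its complement. This gives
$$
\mathbb E\big(f(X)-f(Y)\big)^2\le
m\sum_{j=t}^m\mathbb E\Big[\mathbf 1\{|B_j|\le k\}\big(\nabla_{e_j}f(X^{(j)})\big)^2\Big]+\eta_k(\operatorname{osc}f)^2 .
$$

Both $e_j$ and $B_j$ are $\mathcal G_j$-measurable. On $\{|B_j|\le k\}$, Lemma 10 and (16) show that, given $\mathcal G_j$, the law of $X^{(j)}$ is at most $q^{2k}$ times the law of $X$. The sum over $j$ is therefore at most
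$$
q^{2k}\,\mathbb E\sum_{j=1}^m\big(\nabla_{e_j}f(X)\big)^2=q^{2k}D(f),
$$
because each edge is queried exactly once. Substituting into (17) and summing in (15) proves the lemma. $\square$

### 4.4 Proof of Theorem 4

Add the edges of $G$ in any fixed order, obtaining spanning subgraphs
$$
G_0\subset G_1\subset\dots\subset G_m=G.
$$
Let $\mu_i=\phi_{G_i,w}$, regarded as a measure on subsets of $E$. Hypothesis (2) is preserved by deleting edges, so Lemma 11 applies to every $\mu_i$.

Let $P_i$ be the following chain. It picks a uniform edge of $G$, performs the Glauber update if that edge belongs to $G_i$, and otherwise does nothing. On $L^2(\mu_i)$, the operator $P_i$ is an average of orthogonal projections. Hence it is self-adjoint, with spectrum in $[0,1]$. Its Dirichlet form is
$$
\mathcal E_i(f)=\langle f,(I-P_i)f\rangle_{\mu_i}
=\frac1m\sum_{e\in E(G_i)}\mu_i\big(p_e(1-p_e)(\nabla_ef)^2\big),
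$$
where $p_e$ is the conditional probability that $e$ is open given the other edges.

We have $p_e\ge1/(2qK)$ and $1-p_e\ge1/(2K)$. One of $p_e$ and $1-p_e$ is at least $1/2$, so $p_e(1-p_e)\ge1/(4qK)$. Lemma 11 therefore gives
$$
\operatorname{Var}_{\mu_i}f\le4Kq^{2k+1}m^3\,\mathcal E_i(f)+m\eta_k(\operatorname{osc}f)^2. \tag{18}
$$

*One stage.* The measure $\mu_{i-1}$ is $\mu_i$ conditioned on the new edge being closed. So $g=d\mu_{i-1}/d\mu_i$ takes values in $[0,2K]$. The density of $\mu_{i-1}P_i^T$ with respect to $\mu_i$ is $P_i^Tg$, which also takes values in $[0,2K]$.

Since $(1-x)x^{2T}\le1/(2T)$ on $[0,1]$, the spectral theorem gives $\mathcal E_i(P_i^Tg)\le(2K)^2/(2T)$. By (18),
$$
\|\mu_{i-1}P_i^T-\mu_i\|_{\mathrm{TV}}^2
\le\tfrac14\operatorname{Var}_{\mu_i}(P_i^Tg)
\le K^2\Big(\frac{2Kq^{2k+1}m^3}{T}+m\eta_k\Big).
$$
Choose
$$
k=\Big\lceil\max\Big\{8M,\ \frac{4M}{\log\gamma}\log\frac{2K^2m^5n}{\varepsilon^2}\Big\}\Big\rceil,
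\qquad
T=\Big\lceil\frac{4K^3q^{2k+1}m^7}{\varepsilon^2}\Big\rceil .
$$
Then $\|\mu_{i-1}P_i^T-\mu_i\|_{\mathrm{TV}}\le\varepsilon/m^2$ for every $i$. Also, $N=mT$ is at most $(nK/\varepsilon)^C$ for some $C=C(q,M,\gamma)$.

*All stages.* Let $(Y_t)$ start from $\varnothing$, whose law is $\mu_0$, and run $T$ steps of each of $P_1,\dots,P_m$ in turn. Markov kernels contract total variation distance, so the errors add:
$$
\|\mathcal L(Y_N)-\phi\|_{\mathrm{TV}}\le\varepsilon/m. \tag{19}
$$

*The unmodified chain.* Let $(X_t)$ be Glauber dynamics on $G$ started from $\varnothing$. Let $(S_t)$ be the same dynamics started from $\phi$. Couple the three processes by using the same edge and the same uniform variable at each step.

The update rule is monotone, and any edge whose update $Y$ skips is closed in $Y$. Hence $Y_t\subseteq X_t\subseteq S_t$ for all $t\le N$. By (19),
$$
\mathbb P(X_N\ne S_N)\le\mathbb E|S_N|-\mathbb E|X_N|\le\mathbb E|S_N|-\mathbb E|Y_N|\le m\cdot\frac\varepsilon m=\varepsilon .
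$$
So $X_N$ is within $\varepsilon$ of $\phi$. The distance to stationarity is nonincreasing in time, which proves the theorem. $\square$

## 5. The main theorems

*Proof of Theorem 2.* The function
$$
x\longmapsto\log\frac{a(1+x)}{a+x}
$$
vanishes at $0$. Its derivative $\frac{a-1}{(1+x)(a+x)}$ is decreasing, so it is concave on $[0,\infty)$. Multiplying $w_e$ by $\gamma\ge1$ therefore multiplies $\log s_e$ by at most $\gamma$.

Take $\gamma=1+\delta/2$. Since $\gamma(1-\delta)\le1-\delta/2$, the weights $\gamma w$ satisfy $(C_{\delta/2})$. Theorem 3 with $t=\mathbf 1_U$ gives (2) with $M=M_{\delta/2}$. Theorem 4 now gives the mixing bound. Each step of the chain needs one connectivity test, so the chain can be simulated in polynomial time.

For counting, use the subgraphs $G_i$ of Section 4.4. All of them satisfy $(C_\delta)$. We have $Z_{G_0}=q^n$ and
$$
\frac{Z_{G_{i-1}}}{Z_{G_i}}=\mu_i(\text{the }i\text{th edge is closed})\ge\frac1{2K}.
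$$
By Hoeffding's inequality, polynomially many independent approximate samples estimate each ratio to relative error $\varepsilon/(4m)$, with failure probability at most $1/(4m)$. Dividing $q^n$ by the product of these estimates gives $Z_G$ to relative error $\varepsilon$, with probability at least $3/4$. $\square$

*Proof of Theorem 1.* By (1), there is $\delta=\delta(q,d,\beta)>0$ such that every graph of maximum degree at most $d$ satisfies $(C_\delta)$. The parameter $K$ is a constant, so Theorem 2 gives the mixing bound and the FPRAS. For integer $q$, colour the components of the sample independently and uniformly. $\square$

Theorem 3 also gives the following statement about the phase transition itself.

**Corollary 12.** *Let $q>2$.*

1. *For $d\ge3$ and $\beta<\beta_p(q,d)$, there is $M$ such that every $n$-vertex graph of maximum degree at most $d$ satisfies $\mathbb E\sum_C|V(C)|^2\le Mn$, where the sum is over open components. In particular, with probability tending to one there is no component of linear size. For integer $q$, the number of vertices of any given colour in the Potts model has variance at most $Mn$.*
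2. *For $r\ge2$, the critical inverse temperature of the random-cluster model on $\mathbb Z^r$ is at least $\beta_p(q,2r)$.*

*Proof.* For part 1, take $t\equiv1$ in Theorem 3 and apply Markov's inequality. The variance of a colour count equals $\frac{q-1}{q^2}\mathbb E\sum_C|V(C)|^2$.

For part 2, let $\beta<\beta_p(q,2r)$, and let $\phi^0$ be the free infinite-volume measure. The event $u\leftrightarrow v$ is an increasing union of local events. Applying Theorem 3 to growing boxes therefore gives
$$
\sum_{u,v\in U}\phi^0(u\leftrightarrow v)\le M|U|
$$
for every finite $U$. Take $U$ to be a large box, divide by $|U|$, and use translation invariance. This yields $\sum_v\phi^0(0\leftrightarrow v)\le M$. Hence there is almost surely no infinite cluster. $\square$

For integer $q\ge3$, the threshold in part 1 is sharp. When $\beta>\beta_p$, colour counts on the random $d$-regular graph have variance of order $n^2$ with high probability, by [9, Theorem 1.3].
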